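\documentclass[11pt]{article}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\U{{\bf U}}
\def\Q{{\bf Q}}
\def\Sg{\Sigma}
\def\om{\omega}
\def\ep{\epsilon}
\def\HH{{\cal H}}
\def\T{{\cal T}}
\def\SS{{\cal S}}
\def\Co{{\rm H}}
\def\ii{\sqrt{-1}}
\def\hb{\hfill\vrule height0.18cm width0.14cm\medskip}
\numberwithin{equation}{section}

\title{A short proof of the existence of $n$ closed characteristics on compact convex hypersurfaces in ${\bf R}^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
{\it We give a short variational proof that every compact strictly convex $C^2$ hypersurface in ${\bf R}^{2n}$ carries at least $n$ geometrically distinct closed characteristics. This contains the theorem of H. Liu on P-cyclic symmetric hypersurfaces. For smooth hypersurfaces the bound is due to \c{C}ineli, Ginzburg and G\"urel, who obtained it from Floer theory. The present proof rests on one observation: by attaching a short loop, any sublevel set of Clarke's dual functional can be contracted at a cost arbitrarily close to the least period. As a result, only the shortest closed characteristics need any index computation. Liu's statements on non-hyperbolic and on symmetric closed characteristics follow as well.}
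\end{abstract}

\section{Introduction and main results}

This paper is about the number of closed characteristics on a convex hypersurface. For $n\ge2$, write $\HH(2n)$ for the set of compact $C^2$ hypersurfaces $\Sg\subset\R^{2n}$ that bound a strictly convex neighbourhood of the origin. As in \cite{Eke,LoZ}, strict convexity means that the Gaussian curvature is positive. The same meaning is in force in \cite{Liu}, where indices are defined through the Hessian of the Fenchel transform.

Let $J$ be the standard symplectic matrix, and let $N_\Sg$ be the outward normal with $N_\Sg(y)\cdot y=1$. A {\it closed characteristic} $(\tau,y)$ is a curve on $\Sg$ with
\begin{equation}\label{cc}
\dot y=JN_\Sg(y),\qquad y(\tau)=y(0),\qquad \tau>0.
\end{equation}
Closed characteristics with different images are {\it geometrically distinct}. We let $\T(\Sg)$ contain one closed characteristic $(\tau,y)$ for each image, with $\tau$ its minimal period.

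Suppose that $P$ is symplectic and orthogonal, that $P^k=I_{2n}$ for some $k\ge2$, and that $\ker(P^l-I_{2n})=0$ for $1\le l<k$. The hypersurfaces $\Sg\in\HH(2n)$ with $P\Sg=\Sg$ are called {\it P-cyclic symmetric}, and they form the set $\HH_P(2n)$.

Let $H$ be the positively $2$-homogeneous function equal to $\frac12$ on $\Sg$. Away from the origin, $H$ is $C^2$ and $H''$ is positive definite. On $\Sg$ we have $H'=N_\Sg$. The {\it Floquet multipliers} of $(\tau,y)\in\T(\Sg)$ are the eigenvalues of the time-$\tau$ map of
\begin{equation}\label{lin}
\dot x=JH''(y(s))x.
\end{equation}
They do not depend on the degree of homogeneity chosen for $H$ (\cite{Eke}, Proposition I.6.13). We call $y$ {\it hyperbolic} if exactly two of them, counted with algebraic multiplicity, lie on the unit circle $\U$.

The conjecture that
\begin{equation}\label{conj}
{}^\#\T(\Sg)\ge n\qquad\mbox{for all }\Sg\in\HH(2n)
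\end{equation}
is recorded in Ekeland's book \cite{Eke}. One closed characteristic was found by P. Rabinowitz \cite{Rab} and A. Weinstein \cite{Wei}, and a second by I. Ekeland, L. Lassoued, H. Hofer and A. Szulkin \cite{EkL,EkH,Szu}. Y. Long and C. Zhu \cite{LoZ} obtained $[\frac n2]+1$ by means of their common index jump theorem. The cases $n=3$ and $n=4$ were settled in \cite{WHL} and \cite{Wan}. C. Liu, Y. Long and C. Zhu \cite{LLZ} proved (\ref{conj}) when $\Sg=-\Sg$, and L. Liu and L. Wu \cite{LW} obtained $[\frac{3n}4]$ for certain cyclic symmetries. The main theorem of H. Liu \cite{Liu} is (\ref{conj}) for all $\Sg\in\HH_P(2n)$. His argument combines the common index jump theorem with the Maslov $(P,\om)$-index, symplectic normal forms and splitting numbers.

In 2024, E. \c{C}ineli, V. Ginzburg and B. G\"urel \cite{CGG} proved (\ref{conj}) for all smooth dynamically convex hypersurfaces. They use filtered symplectic homology in every characteristic, the Smith inequality in Floer theory and a refined index recurrence theorem.

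We prove the following with classical finite-dimensional Morse theory.

\medskip
{\bf Theorem 1.1.} {\it Let $\Sg\in\HH(2n)$. If $\T(\Sg)$ is finite, then the minimal periods of its elements take at least $n$ different values. In particular ${}^\#\T(\Sg)\ge n$ for every $\Sg\in\HH(2n)$, and hence for every $\Sg\in\HH_P(2n)$.}
\medskip

The same argument gives the other two theorems of \cite{Liu}, under weaker hypotheses.

\medskip
{\bf Theorem 1.2.} {\it If $\Sg\in\HH(2n)$ and $\T(\Sg)$ is finite, then at least $2[\frac n2]$ elements of $\T(\Sg)$ are non-hyperbolic.}

\medskip
{\bf Theorem 1.3.} {\it If $\Sg\in\HH(2n)$, ${}^\#\T(\Sg)=n$, and $P$ is a symplectic matrix with $P\Sg=\Sg$, then $Py(\R)=y(\R)$ for every $(\tau,y)\in\T(\Sg)$.}

\medskip
{\bf Remark 1.4.} (i) Here is the idea. Let $a$ be the least period, and choose $T=ma$ close to a multiple of every minimal period. A homology class of a sublevel set of the dual functional can survive for a length of at most $a$ (Proposition 4.1). So the homology just below $T$ is created by $(m-1)$-th iterates of shortest closed characteristics, and the homology just above $T$ is killed by their $(m+1)$-th iterates. The Morse indices of these iterates differ by at least $2n+2$. This forces $n$ critical values near $T$, and they come from different closed characteristics. We use no Floer theory, Smith theory, Maslov-type index, normal forms or common index jump theorem.

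(ii) Several ingredients are borrowed. The variational setting and its reduction come from \cite{Cla,EkH}; see also \cite{BBLM}. The cohomological index is that of \cite{FR}. Section 2 is a short account of Bott's theory \cite{Bot} in the form given by Ekeland \cite{Eke}, and Lemma 2.3 is an easy single-orbit relative of the index jump of \cite{LoZ}. Proposition 4.2 follows Gromoll and Meyer \cite{GrM}.

The closest earlier work is \cite{CGG}. That paper also compares the two sides of a recurrence time, and it also uses a bound on the lifetime of homology classes, taken from \cite{GS}. Proposition 4.1 is an elementary counterpart of that bound. Its constant $a$ is the one suggested by the equality of the symplectic homology capacity and the least action \cite{AK,Iri}. The new step is to use this sharp constant to reduce everything to the shortest closed characteristics.

(iii) We use no result of \cite{Liu}. We note that the proof of Proposition 4.3 there appears to lose a term $n$. It equates the Maslov-type index $i(y,1)$ with $\sum_{\om^k=1}i^{\bar P}_\om(\gamma)$, whereas by Definition 2.3 and Lemma 2.7 of \cite{Liu} this sum equals $i(y,1)+n$. For example, $i(y,1)=n$ on the round sphere, while (4.20) and (4.25) of \cite{Liu} show that the sum is at least $2n$. Theorems 1.1--1.3 establish the three theorems of \cite{Liu} without that proposition.
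\medskip

Section 2 computes the indices that we need. Section 3 describes the dual functional, and Section 4 contains the two key propositions and the proofs of the theorems.

Throughout, $S^1=\R/\Z$, and $\Z_l\subset S^1$ is the subgroup of order $l$. The dot product is extended bilinearly to $\C^{2n}$. The $L^2$ inner product and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. Cohomology $\Co^*$ has rational coefficients, and $[x]$ is the integer part of $x$.

\section{Index theory for closed characteristics}

Fix $(\tau,y)\in\T(\Sg)$ and put $B(s)=H''(y(s))^{-1}$. By homogeneity $H''(y)y=H'(y)$. Hence both $y$ and $\dot y$ solve (\ref{lin}), and $Jy\cdot\dot y=y\cdot H'(y)=1$.

For $\om\in\U$, let $E_\om$ be the space of $W^{1,2}_{loc}$ functions $z:\R\to\C^{2n}$ with $z(s+\tau)=\om z(s)$, and set
$$q_\om(z)=\int_0^\tau (B\dot z-Jz)\cdot\dot{\bar z}\,ds,\qquad z\in E_\om .$$
This Hermitian form is a compact perturbation of a coercive one, so its Morse index $j(\om)$ is finite.

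If $z\in\ker q_\om$, then $B\dot z-Jz$ is constant. So $x=B\dot z$ solves (\ref{lin}) and satisfies $x(s+\tau)=\om x(s)$. Therefore $q_\om$ is non-degenerate unless $\om$ is a Floquet multiplier. Conversely, if $c\in\C^{2n}$ and $x$ is a $\tau$-periodic solution of (\ref{lin}), then
\begin{equation}\label{ker}
z=J(c-x)\quad\mbox{satisfies}\quad B\dot z=x,\quad B\dot z-Jz=c .
\end{equation}
These functions $z$ make up $\ker q_1$.

\medskip
{\bf Definition 2.1.} {\it For $l\in\N$, let $i(y^l)$ be the Morse index of the form
$$q^l(z)=\int_0^{l\tau}(B\dot z-Jz)\cdot\dot z\,ds$$
on real $l\tau$-periodic functions. Put $i(y)=i(y^1)$ and $\hat i(y)=\int_0^1j(e^{2\pi\ii\theta})\,d\theta$. We call $l$ admissible for $y$ if no Floquet multiplier $\om\ne1$ satisfies $\om^l=1$.}

\medskip
{\bf Lemma 2.2.} {\it (i) We have $i(y^l)=\sum_{\om^l=1}j(\om)$. If $l$ is admissible, then every element of $\ker q^l$ is $\tau$-periodic.

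(ii) The function $j$ is locally constant away from the Floquet multipliers.

(iii) We have $j(\om)\ge i(y)+n+1$ for all $\om\neq1$ near $1$.

(iv) If $y$ is hyperbolic, then $i(y^l)=l\,\hat i(y)-n-1$ for all $l\in\N$.}

\medskip
{\bf Proof.} The complex $l\tau$-periodic functions split as $\bigoplus_{\om^l=1}E_\om$. The splitting is orthogonal for the Hermitian extension of $q^l$, and this extension equals $lq_\om$ on $E_\om$. This gives (i).

Let $\kappa(v,w)=\ii\,Jv\cdot\bar w$. It is a $J$-invariant Hermitian form of signature $(n,n)$ on $\C^{2n}$. For $\om=e^{\ii\ep\tau}$, multiplication by $e^{\ii\ep s}$ identifies $E_1$ with $E_\om$, and
\begin{equation}\label{exp}
q_\om(e^{\ii\ep s}z)=q_1(z)+\ep\,q'(z)+\ep^2\int_0^\tau Bz\cdot\bar z\,ds,
\end{equation}
where
$$q'(z)=\int_0^\tau\Big(2\,{\rm Re}\,(\ii\,z\cdot B\dot{\bar z})+\kappa(z,z)\Big)ds .$$
So the forms depend continuously on $\ep$, and (ii) follows from non-degeneracy.

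For $z$ as in (\ref{ker}), the integrand of $q'(z)$ is
$$2\,{\rm Re}\,\kappa(c-x,x)+\kappa(c-x,c-x)=\kappa(c,c)-\kappa(x,x).$$
If $x=\alpha y+\beta\dot y$ with $\alpha,\beta\in\C$, then $\kappa(x,x)=-2\,{\rm Im}(\alpha\bar\beta)$, a form of signature $(1,1)$. Thus $q'$ has signature $(n+1,n+1)$ on the $(2n+2)$-dimensional subspace $Y\subset\ker q_1$ parametrized by $(c,\alpha,\beta)$.

Take a maximal negative subspace of $q_1$, and add to it an $(n+1)$-dimensional subspace of $Y$ on which $\ep q'$ is negative. On the two summands the form (\ref{exp}) is negative of order $1$ and of order $|\ep|$ respectively, while the cross terms are $O(\ep)$. So it is negative definite on the sum for small $\ep\ne0$. This proves (iii).

If $y$ is hyperbolic, then $Y=\ker q_1$. The same argument with positive subspaces then gives equality in (iii). By (ii), $j(\om)=i(y)+n+1=\hat i(y)$ for all $\om\ne1$, and (iv) follows from (i). \hb

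{\bf Lemma 2.3.} {\it Let $m\to\infty$ along a sequence of integers such that $\om^m\to1$ for each Floquet multiplier $\om\in\U$ of $y$. Then $m\pm1$ are admissible for large $m$, and
\begin{align*}
i(y^{m+1})&=m\,\hat i(y)+i(y)+o(1),\\
i(y^{m-1})&=m\,\hat i(y)+i(y)-b(y)+o(1),
\end{align*}
where $b(y)\ge 2n+2$ does not depend on $m$.}

\medskip
{\bf Proof.} Write the multipliers on $\U$ as $e^{2\pi\ii\theta_\nu}$, where $0=\theta_0<\theta_1<\dots<\theta_r=1$. Let $j_\nu$ be the value of $j$ on the open arc corresponding to $(\theta_{\nu-1},\theta_\nu)$. By assumption $m\theta_\nu=p_\nu+o(1)$ with integers $p_\nu$, where $p_0=0$ and $p_r=m$. For $0<\nu<r$ and large $m$,
$$p_\nu-1<(m-1)\theta_\nu<p_\nu<(m+1)\theta_\nu<p_\nu+1 .$$
So $m\pm1$ are admissible. Moreover, the $\nu$-th arc contains exactly $p_\nu-p_{\nu-1}$ roots of $\om^{m+1}=1$, and exactly $p_\nu-p_{\nu-1}-\delta_{\nu1}-\delta_{\nu r}$ roots of $\om^{m-1}=1$. Since $\sum_\nu j_\nu(p_\nu-p_{\nu-1})=m\,\hat i(y)+o(1)$, Lemma 2.2(i) gives both formulas with $b(y)=j_1+j_r$. By Lemma 2.2(iii), $b(y)\ge2n+2$. \hb

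\section{Variational properties of closed characteristics}

From now on $\T(\Sg)$ is assumed to be finite. Let
$$\SS=\{l\tau\mid l\in\N,\ (\tau,y)\in\T(\Sg)\}$$
be the set of all periods.

Let $G$ be the Fenchel transform of $H$. It is positively $2$-homogeneous and $G'=(H')^{-1}$. Away from the origin $G$ is $C^2$, and $\mu I_{2n}\le G''\le\mu^{-1}I_{2n}$ for some $\mu>0$.

Let $E$ be the space of functions in $L^2(S^1,\R^{2n})$ with mean zero, on which $S^1$ acts by translation. Let $Mu$ be the primitive of $u\in E$ with mean zero. The self-adjoint operator $L=JM$ acts as $\frac1{2\pi k}$ on the Fourier mode $\{e^{2\pi ksJ}\xi\mid\xi\in\R^{2n}\}$, $k\ne0$. For $t\ge0$ define
$$A(u)=\tfrac12\langle Lu,u\rangle,\qquad F_t(u)=\int_0^1G(u)\,ds-tA(u),\qquad X^t=\{u\in E\mid F_t(u)<0\}.$$
Thus $X^t$ is a sublevel set of Clarke's functional $\int G(u)/A(u)$ on $\{A>0\}$, and it grows with $t$.

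A point $u$ is critical for $F_t$ exactly when $G'(u)-tLu$ is constant, that is, when $x=G'(u)$ is a $1$-periodic solution of $\dot x=tJH'(x)$. So, up to translations and positive multiples, the non-zero critical points of $F_t$ are
$$u_y^l(s)=H'(y(l\tau s)),\qquad (\tau,y)\in\T(\Sg),\quad l\tau=t .$$
The isotropy group of $u=u_y^l$ is $\Z_l$, and $F_t(u)=0$ by homogeneity. The formal Hessian at $u$ is
$$Q(\zeta)=\int_0^1G''(u)\zeta\cdot\zeta\,ds-t\langle L\zeta,\zeta\rangle .$$
The substitution $\zeta(s)=\dot z(ts)$ identifies $tQ$ with the form $q^l$ of Definition 2.1, modulo the constant functions, which lie in $\ker q^l$.

The next lemma is the reduction of Ekeland and Hofer. We include the proof because $\Sg$ is only $C^2$.

\medskip
{\bf Lemma 3.1.} {\it Given $t_*>0$, there are a finite-dimensional invariant subspace $V\subset E$, an invariant open cone $D\subset V\setminus\{0\}$, and an invariant $0$-homogeneous function $\psi:D\to(0,t_*)$ with locally Lipschitz gradient, such that the following hold for $t<t_*$. Here $\pi:E\to V$ is the orthogonal projection.

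(i) The map $\pi:X^t\to\{\psi<t\}$ is an equivariant homotopy equivalence. The set $\{\psi\le t\}$ meets the unit sphere of $V$ in a compact set.

(ii) The map $\pi$ is a bijection from the non-zero critical points of $F_t$ onto the critical points of $\psi$ with value $t$.

(iii) If $l\tau=t$, then $\psi$ is $C^2$ near $v=\pi(u_y^l)$. Its Hessian at $v$ has index $i(y^l)$ and kernel $\pi(\ker Q)$.}

\medskip
{\bf Proof.} Let $V$ be the sum of the Fourier modes with $1\le k\le k_0$, where $2\pi k_0\mu>t_*$, and let $W=V^\perp\subset E$. For $0\le t\le t_*$ and $v\in V$, the function $w\mapsto F_t(v+w)$ is strongly convex on $W$, uniformly in $(t,v)$. It therefore has a unique critical point $w_t(v)$, which is its minimum. Since $F_t'$ is Lipschitz, $w_t(v)$ is locally Lipschitz in $(t,v)$.

Put $u=v+w_t(v)$ and $f_t(v)=F_t(u)$. Then $f$ is $C^1$ in $(t,v)$, with $\nabla f_t(v)=F_t'(u)$ and $\partial_tf_t(v)=-A(u)$. For $v\ne0$ we have $f_0(v)>0$, and $A(u)>0$ wherever $f_t(v)=0$. So for $v\in D:=\{f_{t_*}<0\}$, the function $t\mapsto f_t(v)$ has a unique zero $\psi(v)$, and
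\begin{equation}\label{grad}
\nabla\psi(v)=F_t'(u)/A(u),\qquad t=\psi(v).
\end{equation}
This gives (ii). We have $\{\psi<t\}=\{f_t<0\}$ and $\{\psi\le t\}=\{f_t\le0\}\setminus\{0\}$. By convexity in $w$, the set $X^t$ retracts along segments onto the graph of $w_t$ over $\{f_t<0\}$. This gives (i).

For (iii), note that $u=u_y^l$ is continuous and nowhere zero. So $F_t'$ is $C^1$ near $u$ as a map of $E\cap C^0$ to itself, jointly with $t$. The derivative of its $W$-component in the $W$-direction is the operator
$$\zeta\mapsto{\rm pr}_W\big(G''(u)\zeta-tL\zeta\big).$$
This operator is invertible on $W$, because $Q$ is coercive there. If the image of $\zeta$ is continuous, then so is $G''(u)\zeta$, and hence so is $\zeta$. So the operator is also invertible on $W\cap C^0$.

By the implicit function theorem, $w_t(v)$ is $C^1$ in $(t,v)$ near the critical point, with values in $C^0$. By (\ref{grad}), $\psi$ is $C^2$ there and
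$$\psi''(v)\xi\cdot\xi=Q\big(\xi+w_t'(v)\xi\big)/A(u).$$
The graph of $w_t'(v)$ is the $Q$-orthogonal complement of $W$, and $Q$ is positive on $W$. This proves (iii). \hb

We always take $t_*$ larger than all the levels under discussion. By homogeneity we may restrict $\psi$ to the unit sphere of $V$. There its closed sublevel sets are compact, its critical values lie in $\SS$, and each critical level contains finitely many critical circles.

Since $X^t\ne\emptyset$ for large $t$, the function $\psi$ has a minimum, and this minimum is $a:=\min\SS$. We call $(\tau,y)\in\T(\Sg)$ {\it shortest} if $\tau=a$. Thus
\begin{equation}\label{min}
X^t\ne\emptyset\iff t>a,\qquad\mbox{and}\qquad i(y)=0\ \mbox{ if $y$ is shortest.}
\end{equation}

Let $e\in\Co^2(BS^1)$ be the Euler class, and let $I(t)$ be the least $p\ge0$ such that $e^p=0$ in $\Co^*_{S^1}(X^t)$. This is the Fadell--Rabinowitz index of $X^t$, and it is non-decreasing in $t$.

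\medskip
{\bf Lemma 3.2.} {\it The function $I$ is finite, is locally constant off $\SS$, and increases by at most $1$ across each point of $\SS$. Moreover, $\Co^{2I(t)-1}(X^t)\ne0$ for $t>a$.}

\medskip
{\bf Proof.} We have $I(t)=0$ for $t\le a$, and the gradient flow of $\psi$ shows that $I$ is locally constant off $\SS$. Let $c\in\SS$, and let $U$ be a disjoint union of invariant tubular neighbourhoods of the critical circles at level $c$. Then $e$ vanishes on $U$, because $\Co^2(B\Z_l)=0$. For small $\ep$, the flow deforms $\{\psi<c+\ep\}$ equivariantly into $\{\psi<c-\ep\}\cup U$. Taking cup products gives $I(c+\ep)\le I(c-\ep)+1$. In particular $I$ is finite.

Now let $p=I(t)\ge1$, and consider the Gysin sequence
$$\Co^{2p-1}(X^t)\longrightarrow\Co^{2p-2}_{S^1}(X^t)\stackrel{e}{\longrightarrow}\Co^{2p}_{S^1}(X^t).$$
The non-zero class $e^{p-1}$ lies in the kernel of the second map, so the first group is non-zero. \hb

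For a critical point $v=\pi(u_y^l)$ at level $c$, let $Z\subset V$ be the orthogonal complement of $v$ and of the tangent to its $S^1$-orbit. Put $g(\xi)=\psi(v+\xi)$ for $\xi$ in a small ball of $Z$. This is a $\Z_l$-invariant $C^2$ function, and $0$ is an isolated critical point of index $i(y^l)$. Its {\it critical groups} are
$$C^*(y^l)=\Co^*\big(\{g\le c\},\{g\le c\}\setminus\{0\}\big).$$
We finish this section with two standard facts of Morse theory.

\medskip
{\bf Lemma 3.3.} (cf. Section I.7 of \cite{Cha}) {\it Let $t'<c<t$ and $[t',t]\cap\SS=\{c\}$.

(i) If $\Co^p(X^t,X^{t'})\ne0$, then $C^p(y^l)\ne0$ or $C^{p-1}(y^l)\ne0$ for some $y^l$ with $l\tau=c$.

(ii) If $\Co^p_{S^1}(X^t,X^{t'})\ne0$, then $C^p(y^l)\ne0$ for some $y^l$ with $l\tau=c$.}

\medskip
{\bf Proof.} By Lemma 3.1(i), the second deformation lemma and excision, each of the two groups is a direct sum over the critical circles at level $c$. Each summand is the corresponding cohomology of the pair $S^1\times_{\Z_l}(\{g\le c\},\{g\le c\}\setminus\{0\})$. This pair is a bundle over a circle, so the Wang sequence gives (i). Its equivariant cohomology is the $\Z_l$-invariant part of $C^*(y^l)$, which gives (ii). \hb

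{\bf Lemma 3.4.} (Shifting theorem; Theorem 8.4 and Corollary 8.4 of \cite{MW}) {\it Let $g$ be a $C^2$ function on a Euclidean ball, and let $0$ be an isolated critical point with Morse index $i$ and null space $Z_0$. Let $h:Z_0\to Z_0^\perp$ be the unique small solution, defined near $0$, of $\nabla g(\xi+h(\xi))\in Z_0$. If $\xi\mapsto g(\xi+h(\xi))$ has a local minimum at $0$, in particular if $Z_0=0$, then the critical groups of $g$ at $0$ vanish in every degree other than $i$.}

\section{Proof of the main results}

The following observation is the key to the proof.

\medskip
{\bf Proposition 4.1.} {\it For $t>0$ and $b>a$, the inclusion $X^t\to X^{t+b}$ is null-homotopic.}

\medskip
{\bf Proof.} For $u\in E$ and an interval $\Lambda=[s_0,s_0+\lambda]\subset[0,1]$, define $u_\Lambda\in E$ to be $u((s-s_0)/\lambda)$ on $\Lambda$ and $0$ elsewhere. Then $\int G(u_\Lambda)=\lambda\int G(u)$ and $A(u_\Lambda)=\lambda^2A(u)$. Hence
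\begin{equation}\label{scale}
F_{t+b}(u_\Lambda)=\lambda F_{\lambda(t+b)}(u).
\end{equation}
Let $\lambda_0=t/(t+b)$. As $\lambda$ decreases from $1$ to $\lambda_0$, the maps $u\mapsto u_{[0,\lambda]}$ form a continuous homotopy. By (\ref{scale}), they send $X^t$ into $X^{t+b}$.

By (\ref{min}) we can pick $v\in X^b$, and by (\ref{scale}) we have $v_{[\lambda_0,1]}\in X^{t+b}$. The functions $u_{[0,\lambda_0]}$ and $v_{[\lambda_0,1]}$ vanish outside their respective intervals. Having mean zero, they also have primitives that vanish outside these intervals. So for $0\le\sigma\le1$,
$$F_{t+b}\big((1-\sigma)u_{[0,\lambda_0]}+\sigma v_{[\lambda_0,1]}\big)=(1-\sigma)^2F_{t+b}(u_{[0,\lambda_0]})+\sigma^2F_{t+b}(v_{[\lambda_0,1]})<0 .$$
This continues the homotopy to a constant map. \hb

{\bf Proposition 4.2.} {\it If $y$ is shortest and $l$ is admissible for $y$, then $C^p(y^l)=0$ for $p\ne i(y^l)$.}

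\medskip
{\bf Proof.} A function $u\in E$ fixed by $\Z_l$ has the form $u(s)=\tilde u(ls)$. For such $u$ we have $F_{la}(u)=F_a(\tilde u)\ge0$ by (\ref{min}). So $X^{la}$ contains no $\Z_l$-fixed point. By Lemma 3.1(i), neither does $\{\psi<la\}$.

Let $g$ be the function defining $C^*(y^l)$. By Lemmas 2.2(i) and 3.1(iii), $\Z_l$ acts trivially on the null space $Z_0$ of $g$. The map $h$ of Lemma 3.4 is equivariant by uniqueness, so $\xi+h(\xi)$ is fixed by $\Z_l$ for $\xi\in Z_0$. Hence $g(\xi+h(\xi))\ge la=g(0)$, and Lemma 3.4 applies. \hb

{\bf Proof of Theorem 1.1.}

Let $S$ be the number of different minimal periods. By Dirichlet's theorem on simultaneous approximation, there is a sequence of integers $m\to\infty$ along which
\begin{equation}\label{rec}
{\rm dist}(ma,\tau\Z)\to0\qquad\mbox{and}\qquad\om^m\to1
\end{equation}
for every $(\tau,y)\in\T(\Sg)$ and each of its Floquet multipliers $\om\in\U$. Fix $\delta>0$ such that $a>3\delta$ and every minimal period other than $a$ exceeds $a+4\delta$. Put
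$$t_1=(m-1)a-3\delta,\quad t_2=ma-2\delta,\quad t_3=ma+2\delta,\quad t_4=(m+1)a+3\delta .$$

For large $m$, each minimal period has a multiple in $(ma-\delta,ma+\delta)$. The only other multiples of minimal periods in $[t_1,t_4]$ are $(m-1)a\in(t_1,t_2)$ and $(m+1)a\in(t_3,t_4)$, and these are periods of shortest closed characteristics only. In particular $[t_2,t_3]$ contains at most $S$ points of $\SS$, so Lemma 3.2 gives
\begin{equation}\label{up}
0\le I(t_3)-I(t_2)\le S .
\end{equation}

We have $t_2-t_1=t_4-t_3=a+\delta$. By Proposition 4.1, the restriction maps $\Co^p(X^{t_2})\to\Co^p(X^{t_1})$ and $\Co^p(X^{t_4})\to\Co^p(X^{t_3})$ vanish for $p\ge1$. By exactness, $\Co^p(X^{t_2},X^{t_1})$ maps onto $\Co^p(X^{t_2})$, and $\Co^p(X^{t_3})$ injects into $\Co^{p+1}(X^{t_4},X^{t_3})$. Lemma 3.2 now yields
$$\Co^{2I(t_2)-1}(X^{t_2},X^{t_1})\ne0,\qquad \Co^{2I(t_3)}(X^{t_4},X^{t_3})\ne0 .$$
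By Lemma 2.3, $m\pm1$ are admissible. So Lemma 3.3(i) and Proposition 4.2 give shortest closed characteristics $y$ and $z$, and numbers $\ep_-,\ep_+\in\{0,1\}$, such that
\begin{equation}\label{deg}
2I(t_2)-1=i(y^{m-1})+\ep_-,\qquad 2I(t_3)=i(z^{m+1})+\ep_+ .
\end{equation}
After passing to a subsequence, $y$ and $z$ do not depend on $m$. By (\ref{min}) and Lemma 2.3,
$$2\big(I(t_3)-I(t_2)\big)=m\big(\hat i(z)-\hat i(y)\big)+b(y)-1-\ep_-+\ep_++o(1).$$
The left side is bounded by (\ref{up}), so $\hat i(z)=\hat i(y)$. Since $b(y)\ge2n+2$, we obtain for large $m$
\begin{equation}\label{low}
I(t_3)-I(t_2)\ge n .
\end{equation}
Together with (\ref{up}), this gives $S\ge n$. \hb

{\bf Proof of Theorem 1.2.}

By Lemma 2.3, $m\,\hat i(z)$ is within $o(1)$ of an integer for every shortest $z$. Doubling all terms of the sequence preserves (\ref{rec}). So we may run the preceding proof with $m\,\hat i(z)=2d+o(1)$, where $d=d(m)$ is an integer.

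By (\ref{low}) and Lemma 3.2, the function $I$ jumps at no fewer than $n$ levels in $(t_2,t_3)$. Each closed characteristic has only one period in this interval. It therefore suffices to bound the number of jump levels at which all closed characteristics are hyperbolic.

Let $c$ be such a level, and let $I$ jump there from $p$ to $p+1$. For small $\ep$, the class $e^p$ is non-zero on $X^{c+\ep}$ and zero on $X^{c-\ep}$. Hence $\Co^{2p}_{S^1}(X^{c+\ep},X^{c-\ep})\ne0$. For an iterate of a hyperbolic closed characteristic, $\ker Q$ is two-dimensional, so $Z_0=0$. Lemmas 3.3(ii), 3.4 and 2.2(iv) give a hyperbolic $(\tau,x)\in\T(\Sg)$ with $l\tau=c$ and
$$2p+n+1=l\,\hat i(x)=\big(ma+o(1)\big)\,\hat i(x)/\tau .$$
On the other hand, $2p=m\,\hat i(z)+O(1)$ by (\ref{up}), (\ref{deg}) and Lemma 2.3. There are only finitely many choices of $x$, so for large $m$ we must have $a\,\hat i(x)/\tau=\hat i(z)$. It follows that $2p+n+1=2d$.

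This is impossible when $n$ is even. When $n$ is odd it determines $p$, and hence $c$. So at least $2[\frac n2]$ of the jump levels carry a non-hyperbolic closed characteristic. \hb

{\bf Proof of Theorem 1.3.}

Since $H\circ P=H$ and $P$ is symplectic, $Py$ is a closed characteristic with the same minimal period as $y$. By Theorem 1.1, the $n$ elements of $\T(\Sg)$ have pairwise different minimal periods. Hence $Py(\R)=y(\R)$. \hb

\end{document}
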